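\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{question*}{Open Question}
\numberwithin{equation}{section}

\let\on=\operatorname
\def\R{\mathbb R}
\def\G{\mathcal G}
\def\X{\mathcal X}
\def\ep{\varepsilon}
\def\ph{\varphi}
\def\Diff{\on{Diff}}
\def\dist{\on{dist}}
\def\tdist{\widetilde{\on{dist}}}
\def\Exp{\on{Exp}}
\def\Conf{\on{Conf}}
\def\tConf{\widetilde{\on{Conf}}}
\def\Id{\on{Id}}
\def\dv{\on{div}}

\begin{document}

\title[The $H^1$-Geometry of Diffeomorphism Groups]{The $H^1$-Geometry of Diffeomorphism Groups: A Static Formula for the Geodesic Distance and the Metric Completion}
\author{Claude}
\date{Autonomous unpublished manuscript}

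\begin{abstract}
The Wasserstein--Ebin geometry induces a right-invariant $H^1$-metric on the diffeomorphism group of a closed manifold. We determine the metric completion of this group in every dimension $d\geq2$.

The starting point is a static formula: up to multiplicative constants, the geodesic distance is an infimal convolution of the $H^1$-norm of a displacement field and the square root of the volume of a set on which the diffeomorphism is arbitrary. Our main result then identifies the completion. For $d\geq3$ its points are the approximately differentiable, orientation preserving injections from a measurable subset of the manifold onto a set of full measure, together with a homotopy class in the frame bundle for each particle. On surfaces these classes are replaced by framed braids.

For the standard $H^1$-metrics we also show that the diameter of the group equals $2\pi$ times the square root of the volume, and that the Hopf--Rinow theorem fails even after completion.
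\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and Motivation}
Since the work of Arnold~\cite{Arnold} and Ebin--Marsden~\cite{EM}, right-invariant Sobolev metrics on diffeomorphism groups have provided a common language for hydrodynamics and, later, for shape analysis. Any study of shortest paths for such a metric begins with two questions. How large is the distance between two given diffeomorphisms, and which objects arise as limits of Cauchy sequences?

For the $H^s$-metric on a manifold of dimension $d\geq2$, the picture is understood at both ends of the scale. If $s<1$, the geodesic distance vanishes identically~\cite{MM,BBHM,JM}. If $s>d/2+1$, the completion is a group of Sobolev diffeomorphisms, in which minimizing geodesics exist~\cite{BV}. In between, the distance is non-degenerate~\cite{MM}, but to our knowledge the completion has not been identified for any order.

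The most prominent of these intermediate orders is $s=1$. Its geodesic equation is the higher-dimensional Camassa--Holm equation, which becomes the Euler--$\alpha$ equation under the incompressibility constraint~\cite{HMR}. It is also the order of the metric that the Ebin metric induces on the orbit of a Riemannian metric $g_0$, see~\cite{KLMP}. Recently, Bauer, Michor and Vialard~\cite{BMV} lifted unbalanced optimal transport to the space of Riemannian metrics, and they found that the isotropy fiber of their Wasserstein--Ebin geometry carries the Lagrangian
\begin{equation}\label{eq:fiber}
\|v\|^2=\int_M\big(|v|^2+|\on{Def}v|^2\big)\on{vol}(g_0),\qquad \on{Def}v=\tfrac12\mathcal L_vg_0 .
\end{equation}
The fibers of balanced and unbalanced mass transport have been studied successfully by convex relaxation~\cite{Brenier,GV,GNV}. No convex formulation of~\eqref{eq:fiber} is known, and the article~\cite{BMV} closes by asking what can be said about minimizing geodesics without one. Here we describe the global metric geometry of this fiber by a different method.

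\subsection{Contributions and Open Questions}
There are two cheap ways of deforming a manifold in the $H^1$-metric. One can move all points along a vector field of small $H^1$-norm, or one can do anything at all on a set of small volume. The second statement is Theorem~\ref{thm:support}, and it holds regardless of the shape of the set and the complexity of the isotopy. In Theorem~\ref{thm:static} we show that there is no third way:
\[
\dist(\Id,\ph)\asymp\inf\big\{\|w\|_{H^1}+|U|^{1/2}\;:\;\ph=\exp(w)\circ\chi,\ \chi\text{ isotopic to $\Id$ inside }U\big\},
\]
where $w$ ranges over a fixed $C^1$-neighborhood of zero.

Our main result, Theorem~\ref{thm:completion}, identifies the metric completion on every closed oriented manifold of dimension $d\geq2$ and extends the static formula to it. For $d\geq3$ the description is pointwise, cf.\ Theorem~\ref{thm:explicit}. A limit of diffeomorphisms may annihilate part of the fluid and tear the remainder apart, but it stays injective and approximately differentiable. In addition, each surviving particle remembers the homotopy class of the path traced by its frame. Every object of this kind occurs.

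In Theorem~\ref{thm:diameter} we turn to exact values and to minimizing geodesics. We treat a standard family of $H^1$-metrics, which contains~\eqref{eq:fiber} when $\on{Ric}<g_0$. The diameter of the group is $2\pi\sqrt{\on{Vol}(M)}$, independently of the dimension, the topology and the curvature of $M$. The completion always contains pairs of points without a midpoint. Moreover, a volume preserving diffeomorphism that moves every point far enough is not reached by any shortest path.

These results concern the full fiber. We do not settle the corresponding problems under the incompressibility constraint, nor for the orders $1<s\leq d/2+1$.

\subsection{Relation to Earlier Work}
The closest results are Shnirelman's description of the $L^2$-completion of the volume preserving group in dimension at least three~\cite{Sh85,Sh94}, Clarke's completion of the space of Riemannian metrics~\cite{Clarke}, and the $H^1$-completion of $\Diff([0,1])$ by Di Marino, Natale, Tahraoui and Vialard~\cite{DNTV}. Bauer and Maor~\cite{BM} proved that the diffeomorphism groups of spheres have finite diameter for subcritical orders.

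Several ideas in our proofs come from elsewhere. Compressing the fluid before moving it is the mechanism behind the vanishing distance theorems~\cite{MM,JM}, and Lemma~\ref{lem:ball} is the rescaling argument of~\cite{BM}. Our radial maps are lifts of Fisher--Rao geodesics, as in~\cite{KLMP,Modin}. The lower bound integrates a maximal function along trajectories, following Ambrosio--Lecumberry--Maniglia~\cite{ALM} and Crippa--De Lellis~\cite{CDL}; a stopping time replaces their bound on the compression. Braids with a continuum of strands were introduced for planar ideal fluids by Shnirelman~\cite{Sh99}. Finally, the lower bounds in Section~\ref{sec:diameter} use the cone picture of~\cite{GV,GNV}. For the $H(\dv)$-metric, generalized minimizers whose particles pass through zero volume were found in~\cite{GNV}.

\subsection{Structure of the Article}
Section~\ref{sec:background} fixes the notation and collects the facts from differential topology that we need. Section~\ref{sec:support} treats isotopies with small support, and Section~\ref{sec:static} proves the static formula. The completion is constructed in Section~\ref{sec:completion}. Section~\ref{sec:diameter} contains the results on the diameter and on minimizing geodesics.

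\section{Background}\label{sec:background}
Let $(M,g_0)$ be a closed, connected, oriented Riemannian manifold of dimension $d\geq2$. We write $|E|$ for the volume of a set and put $V=|M|$. A \emph{ball} is a geodesic ball of radius at most $r_0$, where $r_0=r_0(M,g_0)$ is small, and $\lambda B$ is the concentric ball with $\lambda$ times the radius. Constants $C$ depend only on $(M,g_0)$ and on the norm chosen below.

\subsection*{Right-Invariant $H^1$-Metrics}
Fix a Hilbert norm $\|\cdot\|$ on vector fields that is equivalent to the $H^1$-norm. By Korn's inequality, \eqref{eq:fiber} is an example. A smooth path $f_t$ in the identity component $\Diff_0(M)$, with velocity $v_t=\partial_tf_t\circ f_t^{-1}$, has length $\int_0^1\|v_t\|\,dt$. We denote the resulting geodesic distance by $\dist$. Exact constants will be computed for the norms
\begin{equation}\label{eq:standard}
\|v\|^2=\int_M\big(Q(v,v)+(\dv v)^2+c\,|dv^\flat|^2\big)\on{vol}(g_0),
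\end{equation}
where $c>0$ and $Q$ is a Riemannian metric on $M$. By Bochner's formula, \eqref{eq:fiber} has this form with $Q=g_0-\on{Ric}$ and $c=\frac12$, provided that $\on{Ric}<g_0$.

It is convenient to work on the universal covering group $\G$ of $\Diff_0(M)$. Its elements are homotopy classes, with fixed endpoints, of isotopies starting at $\Id$, and they act on $M$ through their endpoints. Let $\nu(f)$ be the infimum of the lengths of the isotopies in the class $f$, and set $\tdist(f,h)=\nu(hf^{-1})$. This is a pseudo-distance, and $\dist$ is its infimum over all lifts. Right-invariance gives $\nu(f^{-1})=\nu(f)$ and $\nu(fh)\leq\nu(f)+\nu(h)$, and therefore
\begin{equation}\label{eq:conj}
\nu(\chi)\leq2\nu(f)+\nu(f\chi f^{-1}).
\end{equation}

We say that $\chi\in\G$ is \emph{supported in} an open set $U$ if some representing isotopy is the identity outside a compact subset of $U$. In this case $f\chi f^{-1}$ is supported in $f(U)$. By the fragmentation lemma~\cite[Chapter~2]{Banyaga}, if the support of an isotopy is covered by open sets, then its class is a finite product of elements of $\G$, each supported in one of these sets.

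\subsection*{Small Displacements}
For a vector field $w$ let $\Exp(w)$ be the class of $x\mapsto\exp_x(tw(x))$, $0\leq t\leq1$. We fix $\kappa>0$ so small that this is an isotopy of $2$-bi-Lipschitz maps whenever $\|w\|_{C^1}\leq\kappa$. More precisely, the bi-Lipschitz constants are at most $1+C\|w\|_{C^1}$. At the image of $x$, the velocity of this isotopy and its gradient are bounded by $C(|w|+|\nabla w|)(x)$. Hence
\begin{equation}\label{eq:exp}
\nu(\Exp w)\leq C\|w\|_{H^1}.
\end{equation}
For sufficiently $C^1$-small fields $w_1,w_2$, the chain rule gives
\begin{equation}\label{eq:comp}
\Exp(w_2)\Exp(w_1)=\Exp(w),\qquad \|w\|_Y\leq C\big(\|w_1\|_Y+\|w_2\|_Y\big)\quad\text{for }Y=C^1,\,H^1 .
\end{equation}
Let $\G^1$ be the analogue of $\G$ for $C^1$-diffeomorphisms. It contains $\G$ as a dense subgroup. By~\eqref{eq:exp}, $\nu$ extends continuously to $\G^1$, and \eqref{eq:conj}--\eqref{eq:comp} remain valid there. The completion of $(\G,\tdist)$, in which points at distance zero are identified, is denoted by $\overline\G$. It is also the completion of $\G^1$.

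\subsection*{Framed Braids}
For a finite set $F\subset M$ let
\[
\Conf_F=\big\{(x_a,L_a)_{a\in F}:\ x_a\in M\text{ distinct},\ L_a:T_aM\to T_{x_a}M\text{ linear},\ \det L_a>0\big\}.
\]
This is a connected manifold. Let $\tConf_F$ be its universal cover, with base point $o_F$ over $(a,\Id)_{a\in F}$. The points of $\tConf_F$ are the \emph{framed braids} starting at $F$. The group $\G^1$ acts continuously on $\tConf_F$ through $1$-jets. We say that $f,h\in\G^1$ \emph{agree on} $K\subset M$ if
\[
f\cdot o_F=h\cdot o_F\qquad\text{for every finite }F\subset K .
\]
In particular, $f$ and $h$ then have the same $1$-jets on $K$. If $d\geq3$, the collision set has codimension at least three and does not affect the fundamental group. A framed braid is then determined by its individual strands, and these can be prescribed independently as long as their endpoints are distinct.

Let $D$ be a finite disjoint union of closed balls with set of centers $F$. By the theorems of Palais and Cerf~\cite{Palais,Cerf}, restriction from $\Diff_0(M)$ to the space of orientation preserving embeddings $D\to M$ is a fibration. Moreover, the $1$-jet map from this space of embeddings to $\Conf_F$ is a weak homotopy equivalence. Lifting homotopies and paths, we obtain:
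\begin{itemize}
\item[(T1)] If $f\in\G$ ends at a map that is the identity on $D$, and if $f\cdot o_F=o_F$, then $f$ is represented by an isotopy that fixes $D$ pointwise.
\item[(T2)] Let $h$ be an orientation preserving $C^1$-embedding of a neighborhood of $D$, and let $\beta\in\tConf_F$ lie over its $1$-jets. Then there is $f\in\G^1$ with $f|_D=h|_D$ and $f\cdot o_F=\beta$.
\end{itemize}
In (T2) one first extends a smooth approximation of $h$ and then corrects it by a $C^1$-small displacement.

\section{Isotopies with Small Support}\label{sec:support}
The aim of this section is the following estimate. Its constant does not depend on $U$ or on $\chi$.

\begin{thm}[The cost of an isotopy is bounded by its support]\label{thm:support}
If $\chi\in\G$ is supported in an open set $U\subset M$, then $\nu(\chi)\leq C|U|^{1/2}$.
\end{thm}

We have no control on the number of factors in a fragmentation of $\chi$. We will therefore conjugate $\chi$, at bounded cost, so that each factor becomes arbitrarily cheap. This requires three lemmas.

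\begin{lem}[Inflating balls]\label{lem:inflate}
Let $B_1,\dots,B_n$ be disjoint open balls of radii at most $r$, and let $0<\ep<\frac12$. There is an isotopy $I_\ep$, supported in $\bigcup B_i$, that preserves the radial segments of each $B_i$ and maps $\ep B_i$ onto $(1-\ep)B_i$ by a homothety in normal coordinates. It satisfies
\[
\nu(I_\ep)\leq C\Big(\sum_i|B_i|\Big)^{1/2}.
\]
For the norms~\eqref{eq:standard}, the constant $C$ can be replaced by $\pi+Cr$.
\end{lem}

\begin{proof}
On the Euclidean unit ball $B$ consider, for $0<s<1$, the Lipschitz vector field
\[
u_s(x)=\frac{x}{d\,s}\quad\text{if }|x|^d\leq s,\qquad\qquad
u_s(x)=\frac{(|x|^{-d}-1)\,x}{d\,(1-s)}\quad\text{if }s\leq|x|^d\leq1,
\]
extended by zero. With $s$ as the time variable, its flow maps $\{|x|^d\leq s_0\}$ homothetically onto $\{|x|^d\leq s_1\}$. Its divergence equals $1/s$ in the first region and $-1/(1-s)$ in the second. Since $u_s$ is a compactly supported gradient field,
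\begin{equation}\label{eq:pi}
\int|Du_s|^2=\int(\dv u_s)^2=\frac{|B|}{s(1-s)},\qquad\text{and}\qquad\int_0^1\frac{ds}{\sqrt{s(1-s)}}=\pi .
\end{equation}

Choose $R,s_1<1$ with $Rs_1^{1/d}>1-\ep$, and put $s_0=s_1\ep^d(1-\ep)^{-d}$. For $s_0\leq s\leq s_1$ we convolve $Ru_s(\cdot/R)$ with a radial mollifier of small support. This preserves radial fields and linear fields, and it does not increase the first two integrals in~\eqref{eq:pi}. The resulting smooth flow has the required mapping properties on $B$.

We rescale this flow to each $B_i$ and run all copies simultaneously, so that the squared norms of the velocities add up. Let $u$ be one of the rescaled fields. Poincar\'e's inequality gives $\int|u|^2\leq Cr^2\int|Du|^2$. In normal coordinates the metric is Euclidean up to $O(r^2)$, and the Christoffel symbols are $O(r)$. Thus $\|u\|^2$ is at most $C$ times the Euclidean integral of $(\dv u)^2$, and for~\eqref{eq:standard} it is at most $1+Cr$ times this integral. The claim follows from~\eqref{eq:pi}.
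\end{proof}

\begin{lem}\label{lem:ball}
If $\chi\in\G$ is supported in a ball $B$, then $\nu(\chi)\leq C|B|^{1/2}$.
\end{lem}

\begin{proof}
For small $\ep$ the support lies in $(1-\ep)B$. Then $I_\ep^{-1}\chi I_\ep$ is a copy of $\chi$ rescaled by the factor $\ep/(1-\ep)$, and its length is $O(\ep^{d/2})$. Apply~\eqref{eq:conj} and let $\ep\to0$.
\end{proof}

\begin{lem}[Sets of codimension two move for free]\label{lem:capacity}
Let $L$ be a finite union of compact submanifolds of codimension at least two, and let $f_t$ be an isotopy with velocity $v_t$. Then there are arbitrarily short isotopies $f'_t$ that coincide with $f_t$ near $L$ for all $t$, and whose velocities are pointwise multiples of $v_t$.
\end{lem}

\begin{proof}
The set $L$ has zero capacity. Indeed, logarithmic cutoffs provide smooth functions $\eta_k$, each equal to one near $L$, with $\eta_k\to0$ in $H^1$. Take the flow of $(\eta_k\circ f_t^{-1})\,v_t$ for large $k$.
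\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:support}]
Let $\chi_t$ be a representing isotopy with compact support $S_0\subset U$.

\smallskip\noindent\textbf{Choosing a hypersurface.}
For small $r$ let $P$ be a maximal $r$-separated subset of $S_0$. Around its points choose balls $B_j\subset U$ with radii in $(r,2r)$. They cover $S_0$, and they split into $N=N(d)$ families of disjoint balls. By Sard's theorem we may choose the radii so that $S=\bigcup\partial B_j$ has normal crossings and does not meet $P$. Each $y\in S$ is then the center of a chart onto $\{|x|<2\}$ in which $S$ is a union of coordinate hyperplanes. Let $W_y=\{|x|<1\}$ in this chart.

We claim that for every $\eta>0$ there is $f\in\G$ such that
\begin{equation}\label{eq:shrink}
\nu(f)<\eta\qquad\text{and}\qquad f(S\cap\overline{W_y})\subset B(y,\eta).
\end{equation}
To see this, take the flow of a compactly supported radial field in the chart that shrinks $\overline{W_y}$ into $B(y,\eta)$. Apply Lemma~\ref{lem:capacity} with $L=S\cap\partial W_y$, which has codimension two. The short isotopy obtained in this way still fixes the origin and preserves each ray, and it moves $L$ as the original flow does. Since $S\cap\overline{W_y}$ is the union of the segments from the origin to $L$, the claim follows.

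\smallskip\noindent\textbf{Compressing the support onto the hypersurface.}
By Lemma~\ref{lem:capacity} there is an arbitrarily short isotopy $\chi'_t$, supported in $S_0$, that equals $\chi_t$ near $P$. It therefore suffices to prove the estimate for $(\chi'_t)^{-1}\chi_t$. So we may assume that $\chi$ is supported in $\Omega=\bigcup B_j\setminus P$.

Let $J_\ep$ be the product of the $N$ inflations that Lemma~\ref{lem:inflate} associates with our families. Then $\nu(J_\ep)\leq C|U|^{1/2}$ for all $\ep$. As $\ep\to0$, the $k$-th inflation converges locally uniformly on $M\setminus P$ to a continuous map. This map retracts the punctured balls of the $k$-th family onto their boundaries and fixes all other points. In particular it sends $M\setminus P$ into itself, and it sends every point that it moves into $S$. Consequently $J_\ep$ converges locally uniformly on $\Omega$ to a continuous map $J:\Omega\to S$.

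\smallskip\noindent\textbf{Fragmentation.}
The open sets $J^{-1}(W_y)$ cover $\Omega$. We write $\chi=\chi_1\cdots\chi_n$, where each $\chi_i$ is supported in one of them. This factorization does not depend on $\ep$. Fix $i$ and a small $\eta$, and take $f$ from~\eqref{eq:shrink} for the corresponding $y$. By uniform convergence, $fJ_\ep\chi_iJ_\ep^{-1}f^{-1}$ is supported in $B(y,\eta)$ for all small $\ep$. Lemma~\ref{lem:ball} and~\eqref{eq:conj} give
\[
\limsup_{\ep\to0}\nu(J_\ep\chi_iJ_\ep^{-1})\leq2\eta+C\eta^{d/2}.
\]
Since $\eta$ is arbitrary, the left-hand side is zero. It remains to let $\ep\to0$ in
\[
\nu(\chi)\leq2\nu(J_\ep)+\sum_{i=1}^n\nu(J_\ep\chi_iJ_\ep^{-1}).\qedhere
\]
\end{proof}

\section{A Static Formula for the Geodesic Distance}\label{sec:static}
We now show that~\eqref{eq:exp} and Theorem~\ref{thm:support} account for all short paths.

\begin{thm}[The geodesic distance as an infimal convolution]\label{thm:static}
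For $f\in\G$ let
\[
\Delta(f)=\inf\big\{\|w\|_{H^1}+|U|^{1/2}\;:\;f=\Exp(w)\chi,\ \|w\|_{C^1}\leq\kappa,\ \chi\in\G\text{ supported in }U\big\}.
\]
Then $C^{-1}\Delta(f)\leq\nu(f)\leq C\Delta(f)$. Taking the infimum over all lifts of $\ph\in\Diff_0(M)$ gives the corresponding formula for $\dist(\Id,\ph)$.
\end{thm}

For the construction of the completion we need the lower bound with a variable threshold.

\begin{prop}[Decomposition of a path]\label{prop:decomp}
Let $f\in\G$, $\ell>\nu(f)$ and $0<\lambda\leq\kappa$. Then $f=\Exp(w)\chi$, where $w$ is smooth, $\chi$ is supported in an open set $U$, and
\[
\|w\|_{C^1}\leq\lambda,\qquad\|w\|_{H^1}\leq C\ell,\qquad|U|\leq C\ell^2/\lambda^2 .
\]
\end{prop}

\begin{proof}
Choose a representing isotopy $f_t$ of length less than $\ell$, with velocity $v_t$, and embed $M$ in some $\R^m$. Let $k_t$ be a sufficiently large constant multiple of the maximal function of $|v_t|+|\nabla v_t|$, taken over balls of radius at most $r_0$. It is continuous in $(t,x)$. The maximal theorem and the pointwise inequality for Sobolev functions~\cite{Hajlasz} give
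\[
\|k_t\|_{L^2}\leq C\|v_t\|,\qquad|v_t|+|\dv v_t|\leq k_t,\qquad|v_t(x)-v_t(y)|\leq|x-y|\big(k_t(x)+k_t(y)\big).
\]

\smallskip\noindent\textbf{The exceptional set.}
Put $\mu=\lambda/C_1$, where $C_1$ is a large constant fixed below, and define
\[
\gamma_t(a)=\int_0^tk_s(f_s(a))\,ds,\qquad K=\{\gamma_1\leq\mu\},\qquad U=M\setminus K .
\]
As long as $\gamma_t(a)\leq\mu$, we have $\det Df_t(a)\geq e^{-\mu}$. Furthermore,
\[
\min(\gamma_1,\mu)=\int_0^1(k_t\circ f_t)\,\mathbf 1_{\{\gamma_t\leq\mu\}}\,dt .
\]
Minkowski's inequality and a change of variables yield
\begin{equation}\label{eq:stopped}
\|\min(\gamma_1,\mu)\|_{L^2}\leq C\ell,\qquad\text{and hence}\qquad|U|\leq C\ell^2/\mu^2 .
\end{equation}
If $K$ is empty we take $w=0$, so assume that it is not.

\smallskip\noindent\textbf{The displacement of the remaining particles.}
Let $p_t(a)=f_t(a)-a\in\R^m$, and let $O=\{\gamma_1<2\mu\}$, an open neighborhood of the compact set $K$. For $a,b\in O$, Gronwall's lemma gives $|f_t(a)-f_t(b)|\leq e^{4\mu}|a-b|$. Integrating the velocity, we get
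\[
|p_t(a)-p_t(b)|\leq e^{4\mu}\big(\gamma_1(a)+\gamma_1(b)\big)|a-b| .
\]
Thus $p_t|_O$ is $C\mu$-Lipschitz, and $|p_t|+|Dp_t|\leq C\gamma_1$ on $O$.

Extend each component of $p_t|_O$ to $M$ by McShane's formula. The extension $\hat p_t$ is continuous in $(t,a)$, bounded by $C\mu$, and $C\mu$-Lipschitz in $a$. Let $\hat p^{\,\ep}_t$ be approximations with the same bounds, smooth in $(t,a)$, that converge uniformly as $\ep\to0$. Choose a cutoff $\zeta\in C_c^\infty(O)$ equal to one near $K$, and set
\[
q_t=\zeta\,p_t+(1-\zeta)\big(\hat p^{\,\ep}_t-\hat p^{\,\ep}_0\big).
\]
On $O$ the last bracket converges uniformly to $p_t$. For small $\ep$ we therefore have $\|q_t\|_{C^1}\leq C\mu$ for all $t$. Also $q_0=0$, and $q_t=p_t$ near $K$.

\smallskip\noindent\textbf{The factorization.}
Let $\Pi$ be the nearest point projection onto $M$, and put $w_t(a)=\exp_a^{-1}\Pi(a+q_t(a))$. Then $|w_t|+|\nabla w_t|\leq C(|q_t|+|Dq_t|)$. If $C_1$ is large enough, it follows that $\|w_t\|_{C^1}\leq\lambda$ for all $t$. It also follows that $w=w_1$ satisfies $|w|+|\nabla w|\leq C\min(\gamma_1,\mu)$, so $\|w\|_{H^1}\leq C\ell$ by~\eqref{eq:stopped}.

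The isotopy $a\mapsto\exp_aw_t(a)$ represents $\Exp(w)$, because the $C^1$-ball is convex. It coincides with $f_t$ near $K$ for all $t$. Hence $\chi=\Exp(w)^{-1}f$ is supported in $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:static}]
The upper bound on $\nu$ follows from~\eqref{eq:exp} and Theorem~\ref{thm:support}. The lower bound is Proposition~\ref{prop:decomp} with $\lambda=\kappa$.
\end{proof}

\section{The Metric Completion}\label{sec:completion}

\subsection*{Generalized Diffeomorphisms}
The static formula suggests that a limit of diffeomorphisms should look like a $C^1$-isotopy outside sets of small volume. We turn this into a definition.

\begin{defn}[Generalized diffeomorphisms]\label{def:gen}
Consider measurable sets $K_1\subset K_2\subset\cdots\subset M$ and elements $f_j\in\G^1$ such that $f_{j+1}$ and $f_j$ agree on $K_j$, and $|f_j(K_j)|\to V$. These data define a \emph{generalized diffeomorphism} $\Phi$. It consists of the domain $A=\bigcup K_j$ and the framed braids
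\[
\beta_F(\Phi)=f_j\cdot o_F,\qquad F\subset K_j\text{ finite}.
\]
Its \emph{underlying map} $\ph:A\to M$ equals $f_j$ on $K_j$, and we put $D\ph=Df_j$ there.

Two generalized diffeomorphisms \emph{agree on} a subset $K$ of both domains if they have the same braids for all finite $F\subset K$. We identify them if they agree on a measurable set $K$ with $|\ph(K)|=V$. The resulting space is denoted by $\X$.
\end{defn}

The group $\G^1$ maps to $\X$ and acts on it from the left. For $\Phi,\Psi\in\X$ we define
\begin{equation}\label{eq:delta}
\delta(\Phi,\Psi)=\inf\big\{\|w\|_{H^1}+|M\setminus\ph(K)|^{1/2}\;:\;\Psi\text{ and }\Exp(w)\Phi\text{ agree on }K\big\}.
\end{equation}
Here $K$ is measurable, possibly empty, and $w$ is a $C^1$-field with $\|w\|_{C^1}\leq\kappa$. We can now state the main result of the article.

\begin{thm}[The completion of the diffeomorphism group]\label{thm:completion}
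Let $d\geq2$. The assignment $\Phi\mapsto\lim_jf_j$ is a well-defined bijection $\iota:\X\to\overline\G$, and
\begin{equation}\label{eq:main}
C^{-1}\delta(\Phi,\Psi)\leq\tdist(\iota\Phi,\iota\Psi)\leq C\,\delta(\Phi,\Psi)\qquad\text{for all }\Phi,\Psi\in\X .
\end{equation}
The metric completion of $(\Diff_0(M),\dist)$ is the orbit space $\X/\pi_1(\Diff_0(M))$.
\end{thm}

In dimension at least three, Definition~\ref{def:gen} reduces to pointwise conditions.

\begin{thm}[A pointwise description]\label{thm:explicit}
Let $d\geq3$. Up to null sets, the elements of $\X$ are exactly the triples $(A,\ph,\beta)$ such that:
\begin{enumerate}
\item $A\subset M$ is measurable, and $\ph:A\to M$ is measurable and injective;
\item $\ph$ is approximately differentiable with $\det D\ph>0$ almost everywhere, and $\int_A\det D\ph=V$;
\item $\beta$ assigns to each $a\in A$, measurably, a homotopy class of paths in the frame bundle $\Conf_{\{a\}}$ from $(a,\Id)$ to $(\ph(a),D\ph(a))$.
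\end{enumerate}
\end{thm}

\begin{rem}[Examples]
For $d\geq3$ the completion contains every permutation of the cubes of a grid on a flat torus. It contains every orientation preserving diffeomorphism, whether or not it is isotopic to the identity, and it contains maps that spread a small ball over almost all of $M$.

The classes $\beta$ cannot be dropped. Suppose that $\Phi$ and $\Psi$ have the same underlying map and carry the classes $\beta$ and $\beta'$. Any $w$ admissible in~\eqref{eq:delta} vanishes to first order on $\ph(K)$, so $\beta=\beta'$ on $K$. Hence
\[
\delta(\Phi,\Psi)=\big|\ph(\{\beta\neq\beta'\})\big|^{1/2}.
\]
On $S^3$, for instance, a limit of diffeomorphisms records for each particle the parity of the number of full turns that it has made.
\end{rem}

The proof of Theorem~\ref{thm:completion} needs a version of Theorem~\ref{thm:support} for measurable sets.

\begin{lem}\label{lem:measurable}
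If $f,h\in\G^1$ agree on a measurable set $K$, then $\tdist(f,h)\leq C|M\setminus f(K)|^{1/2}$.
\end{lem}

\begin{proof}
The element $\chi=hf^{-1}$ agrees with $\Id$ on $K'=f(K)$. Fix a small $\ep>0$. For each $r>0$, Vitali's theorem provides finitely many disjoint closed balls $B_i$, of radii $r_i\leq r$ and total volume at least $|K'|-\ep$, whose set of centers $F$ lies in $K'$.

At the centers, $\chi$ has the $1$-jet of the identity. On $B_i$ it is therefore of the form $x\mapsto\exp_xz(x)$, where $|\nabla z|+|z|/r_i\to0$ uniformly as $r\to0$. Cut off $z$ in the shells $B_i\setminus(1-\ep)B_i$. This gives a global field $z'$ with $\|z'\|_{C^1}\to0$ as $r\to0$. Since $z'$ vanishes to first order on $F$, the element $\Exp(z')^{-1}\chi$ fixes $o_F$. Its endpoint is the identity on each $(1-\ep)B_i$.

Approximate this element in $\G^1$ by a smooth $\chi'\in\G$ whose endpoint is the identity on each $(1-2\ep)B_i$. A close approximation still fixes $o_F$. By (T1), $\chi'$ is supported in the complement of $\bigcup(1-3\ep)B_i$, and Theorem~\ref{thm:support} gives
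\[
\nu(\chi')\leq C\big(|M\setminus K'|+C\ep\big)^{1/2}.
\]
As $r\to0$ we can arrange that $\chi'\to\chi$ in $\G^1$, so the same bound holds for $\nu(\chi)$. Finally let $\ep\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:completion}]
Let $\Phi$ and $\Psi$ be given by $(K_j,f_j)$ and $(L_j,h_j)$.

\smallskip\noindent\textbf{The upper bound.}
By Lemma~\ref{lem:measurable}, $\tdist(f_j,f_k)\leq C|M\setminus f_j(K_j)|^{1/2}$ for $k\geq j$, so $(f_j)$ is a Cauchy sequence. Suppose that $\Psi$ and $\Exp(w)\Phi$ agree on $K$. Then $h_j$ and $\Exp(w)f_j$ agree on $K\cap K_j\cap L_j$. The same lemma and~\eqref{eq:exp} give
\[
\tdist(f_j,h_j)\leq C\|w\|_{H^1}+C|M\setminus\ph(K\cap K_j\cap L_j)|^{1/2}.
\]
Letting $j\to\infty$ proves the upper bound in~\eqref{eq:main}. In particular, $\iota$ is well defined.

\smallskip\noindent\textbf{The lower bound.}
Let $\ell>\tdist(\iota\Phi,\iota\Psi)$ and $0<\lambda\leq\kappa$. We claim that $\Psi$ and $\Exp(w)\Phi$ agree on $K$ for some $w$ and $K$ with
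\begin{equation}\label{eq:threshold}
\|w\|_{C^1}\leq\lambda,\qquad\|w\|_{H^1}\leq C\ell,\qquad|M\setminus\ph(K)|\leq C\ell^2/\lambda^2 .
\end{equation}
For large $j$ we have $\tdist(f_j,h_j)<\ell$. Write $h_jf_j^{-1}=\Exp(w')p$, where $p\in\G$ has $\nu(p)<\ell$ and $w'$ is as $C^1$-small as we please. Apply Proposition~\ref{prop:decomp} to $p$ with threshold $\lambda/C$, and combine the two displacements by~\eqref{eq:comp}. We obtain
\[
h_j=\Exp(w)\chi f_j,
\]
where $w$ is as in~\eqref{eq:threshold} and $\chi$ is supported in a set $U$ with $|U|\leq C\ell^2/\lambda^2$.

Thus $h_j$ and $\Exp(w)f_j$ agree on $E=f_j^{-1}(M\setminus U)$. We take $K=E\cap K_j\cap L_j$. Since $\Exp(w)$ is $2$-bi-Lipschitz, $|f_j(E\setminus L_j)|\leq C|h_j(E\setminus L_j)|$. Therefore
\[
|M\setminus\ph(K)|\leq|U|+|M\setminus f_j(K_j)|+C|M\setminus h_j(L_j)| .
\]
The last two terms tend to zero, which proves~\eqref{eq:threshold}. The choice $\lambda=\kappa$ gives the lower bound in~\eqref{eq:main}.

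\smallskip\noindent\textbf{Injectivity.}
Suppose that $\iota\Phi=\iota\Psi$. Apply~\eqref{eq:threshold} with $\lambda=2^{-n}\kappa$ and $\ell=4^{-n}$. This yields fields $w_n\to0$ in $C^1$ and sets $E_n$ with $\sum_n|M\setminus\ph(E_n)|<\infty$. As $\ph$ is injective, the set $K=\liminf E_n$ satisfies $|\ph(K)|=V$. Every finite $F\subset K$ is contained in $E_n$ for all large $n$, and so
\[
\beta_F(\Psi)=\Exp(w_n)\cdot\beta_F(\Phi)\longrightarrow\beta_F(\Phi).
\]
Hence $\Phi=\Psi$ in $\X$.

\smallskip\noindent\textbf{Surjectivity.}
Represent a point of $\overline\G$ by a sequence $p_n\in\G$ with $\tdist(p_n,p_{n+1})<4^{-n}$. By Proposition~\ref{prop:decomp},
\[
p_{n+1}=\Exp(w_n)\chi_np_n,\qquad\|w_n\|_{C^1}\leq2^{-n}\kappa,
\]
where $\chi_n$ is supported in an open set $U_n$ with $|U_n|\leq C4^{-n}$. We delete the factors $\chi_n$ and put
\[
f_{j,n}=\Exp(w_{n-1})\cdots\Exp(w_j)\,p_j,\qquad K_j=\{a:\ p_n(a)\notin U_n\text{ for all }n\geq j\}.
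\]
The norms $\|w_n\|_{C^1}$ are summable. Hence $f_{j,n}$ converges in $\G^1$ to some $f_j$ as $n\to\infty$, the maps $f_jf_{j,n}^{-1}$ are $C$-bi-Lipschitz, and $\tdist(f_j,p_j)\leq C2^{-j}$.

By induction on $n$, the elements $f_{j,n}$ and $p_n$ agree on $K_j$. The sets $K_j$ increase, so passing to the limit shows that $f_j$ and $f_{j+1}$ agree on $K_j$.

Now let $a\notin K_j$, and let $n\geq j$ be the first index with $p_n(a)\in U_n$. Then $p_n(a)=f_{j,n}(a)$, so $f_j(a)\in f_jf_{j,n}^{-1}(U_n)$. It follows that
\[
|M\setminus f_j(K_j)|\leq C\sum_{n\geq j}|U_n|\longrightarrow0 .
\]
Thus $(K_j,f_j)$ defines an element $\Phi\in\X$, and $\iota\Phi=\lim p_n$.

\smallskip\noindent\textbf{Passing to $\Diff_0(M)$.}
The subgroup $\Gamma=\pi_1(\Diff_0(M))$ is central in $\G$. Each $z\in\Gamma$ therefore acts on $\overline\G$ as an isometry that moves every point by the distance $\nu(z)$. We claim that the nonzero values of $\nu$ on $\Gamma$ are bounded away from zero.

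Indeed, if $\nu(z)$ is small, then Proposition~\ref{prop:decomp} gives $z=\Exp(w)\chi$, where $\chi$ is represented by an isotopy that fixes a nonempty open set pointwise. Since $z$ is a loop, $w$ vanishes on this set. So $z$ fixes $o_F$ for every finite subset $F$ of it. Now $z$ acts on $\tConf_F$ as a deck transformation, and up to equivariant isomorphism $\tConf_F$ depends only on the cardinality of $F$. Hence $z$ acts trivially on all these spaces. It thus agrees with $\Id$ on $M$, and $\nu(z)=0$ by Lemma~\ref{lem:measurable}.

Consequently the $\Gamma$-orbits in $\overline\G$ are closed. The quotient $\overline\G/\Gamma$ is then a complete metric space, and it contains $(\Diff_0(M),\dist)$ isometrically as a dense subset.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
We use Whitney's theorem~\cite{Whitney}: a measurable map is approximately differentiable almost everywhere if and only if it coincides with $C^1$-maps outside sets of arbitrarily small measure. Together with the change of variables formula, it shows that every element of $\X$ gives a triple as stated. Since $d\geq3$, this triple determines all the braids.

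Conversely, let a triple be given and fix $\ep>0$. By the theorems of Whitney and Lusin, there is a compact set $K\subset A$ with $|A\setminus K|<\ep$ on which $\beta$ is continuous and $(\ph,D\ph)$ is the $1$-jet of a $C^1$-map $h$ defined near $K$. This map is injective on $K$ and has positive Jacobian there. It is therefore an embedding on a neighborhood of $K$.

On a small ball around $a\in K$, the $1$-jet of $h$ has a unique continuous lift through $\beta(a)$. If the ball is small enough, this lift equals $\beta$ at all points of $K$ in the ball, because both are continuous lifts of the same map. By Vitali's theorem, finitely many disjoint closed balls of this kind cover $K$ up to measure $\ep$. As $d\geq3$, the values of $\beta$ at their centers form a framed braid. By (T2), there is $f\in\G^1$ that induces $\ph$, $D\ph$ and $\beta$ on a set $E\subset A$ with $|A\setminus E|<2\ep$.

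Let $f_j$ and $E_j$ be obtained in this way for $\ep=2^{-j}$, and put $K_j=\bigcap_{k\geq j}E_k$. These sets increase to almost all of $A$, and $f_j$ and $f_{j+1}$ agree on $K_j$. Finally, $|f_j(K_j)|=\int_{K_j}\det D\ph\to V$.
\end{proof}

\section{The Diameter and Minimizing Geodesics}\label{sec:diameter}
In this section the norm is of the form~\eqref{eq:standard}, and $d_Q$ denotes the distance of the Riemannian metric $Q$. The preceding results let us discard sets of small volume, and this makes it possible to compute some distances exactly.

\begin{thm}[Exact distances and the failure of the Hopf--Rinow theorem]\label{thm:diameter}
Let $d\geq2$.
\begin{enumerate}
\item The diameter of $(\Diff_0(M),\dist)$ is $2\pi\sqrt V$.
\item Let $\ph\in\Diff_0(M)$ be volume preserving, with $d_Q(a,\ph(a))>2\pi$ for all $a$. Then $\dist(\Id,\ph)=2\pi\sqrt V$, and every path from $\Id$ to $\ph$ in $\Diff_0(M)$ is strictly longer.
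\item Two generalized diffeomorphisms with disjoint domains are at distance $\pi\sqrt V$, and they have no midpoint in the completion. Such pairs exist on every $M$. In particular, the completion is never a geodesic space.
\end{enumerate}
\end{thm}

For the Lagrangian~\eqref{eq:fiber}, part (2) applies for example to the translation by half a period on $\R^d/(L\mathbb Z)^d$ with $L>4\pi$.

\begin{proof}
For a path $f_t$ put $\rho(t,a)=\sqrt{\det Df_t(a)}$. A change of variables gives
\begin{equation}\label{eq:cone}
\int_M\rho^2=V,\qquad\|v_t\|^2\geq\int_M\Big(4(\partial_t\rho)^2+\rho^2\,Q(\partial_tf_t,\partial_tf_t)\Big).
\end{equation}
We also note that Vitali's theorem provides finite families of disjoint closed balls, of arbitrarily small radii, that fill any open set up to arbitrarily small volume.

\smallskip\noindent\textbf{The upper bound in (1).}
Let $\chi\in\G$ and $\eta>0$. Choose finitely many disjoint closed balls $B_i$ of radii at most $\eta$ and total volume greater than $V-\eta$. By Lemma~\ref{lem:capacity} we may assume, at a cost of $\eta$, that $\chi$ is supported away from their centers. For small $\ep$, the element $I_\ep\chi I_\ep^{-1}$ is then supported outside $\bigcup(1-\ep)B_i$, in a set of volume less than $\eta$. Lemma~\ref{lem:inflate}, Theorem~\ref{thm:support} and~\eqref{eq:conj} give
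\[
\nu(\chi)\leq\eta+2(\pi+C\eta)\sqrt V+C\sqrt\eta .
\]
Now let $\eta\to0$.

\smallskip\noindent\textbf{The lower bound in (1).}
We first construct volume preserving maps $\ph_n\in\Diff_0(M)$ whose operator norms $|D\ph_n|\geq1$ tend to infinity almost everywhere. Cover almost all of $M$ by countably many disjoint closed round balls in volume preserving charts. On each of the first $n$ of them, rotate the $(x_1,x_2)$-plane by the angle $n\,b(|x|^2)$. Here $b$ is a fixed smooth function for each ball, with $b'<0$ inside, that vanishes to infinite order at the boundary.

Take a path from $\Id$ to $\ph_n$ with energy $\mathcal E_n=\int_0^1\|v_t\|^2dt\leq\dist(\Id,\ph_n)^2+1/n$. These energies are bounded by the previous step. Put $m_n(a)=\min_t\rho(t,a)\leq1$. Since $\log|D\ph_n|\leq\int_0^1|\nabla v_t|\circ f_t\,dt$, we have
\[
\int_Mm_n^2\log^2|D\ph_n|\leq\int_0^1\!\!\int_M\rho^2\,|\nabla v_t|^2\circ f_t\,dt\leq C\mathcal E_n .
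\]
Hence $m_n\to0$ in measure, and therefore in $L^2$.

For each $a$, the function $\rho(\cdot,a)-m_n(a)$ takes the same value at $t=0$ and $t=1$, and it has a zero. We extend it periodically and apply Wirtinger's inequality on a unit interval starting at this zero. Together with~\eqref{eq:cone}, and with norms taken in $L^2([0,1]\times M)$, this gives
\[
\sqrt{\mathcal E_n}\geq2\|\partial_t\rho\|_{L^2}\geq2\pi\|\rho-m_n\|_{L^2}\geq2\pi\big(\sqrt V-\|m_n\|_{L^2}\big).
\]
Thus $\dist(\Id,\ph_n)\to2\pi\sqrt V$.

\smallskip\noindent\textbf{Proof of (2).}
Given a path from $\Id$ to $\ph$, let $l(t,a)$ be the $Q$-length of the trajectory of $a$ up to time $t$. Then $l(1,a)>2\pi$. The functions
\[
Y_t(a)=\rho(t,a)\,e^{i\pi l(t,a)/l(1,a)}
\]
form a path from $1$ to $-1$ on the sphere of radius $\sqrt V$ in $L^2(M;\mathbb C)$. Its length is therefore at least $\pi\sqrt V$. By~\eqref{eq:cone}, $2\|\partial_tY_t\|_{L^2}\leq\|v_t\|$, with strict inequality whenever $v_t\neq0$. So the given path is strictly longer than $2\pi\sqrt V$, and (1) supplies the value of the distance.

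\smallskip\noindent\textbf{The lower bound in (3).}
Choose an embedding $e$ of $M$ into a small part of a Euclidean unit sphere, so that $4|de(\xi)|^2\leq Q(\xi,\xi)$ for all $\xi\in TM$. For $\Phi\in\X$ let
\[
Z_\Phi=\sqrt{\det D\ph}\;\,e\circ\ph
\]
on the domain of $\Phi$, and $Z_\Phi=0$ elsewhere. This is a point on the sphere of radius $\sqrt V$ in $L^2$, and it depends only on the underlying map. By~\eqref{eq:cone}, $Z$ is $\frac12$-Lipschitz on $\Diff_0(M)$ with respect to the spherical distance. If $\Phi$ is given by $(K_j,f_j)$, then $Z_{f_j}\to Z_\Phi$ in $L^2$. So $Z$ is $\frac12$-Lipschitz on the completion.

If $\Phi$ and $\Psi$ have disjoint domains, then $Z_\Phi\perp Z_\Psi$. Their distance is therefore at least $\pi\sqrt V$.

\smallskip\noindent\textbf{The upper bound in (3).}
Let $\eta>0$, and choose $f,h\in\G$ within distance $\eta$ of $\Phi$ and $\Psi$. If they are close enough, then $p=hf^{-1}$ satisfies
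\[
\int_M\sqrt{\det Dp}=\int_M|Z_f|\,|Z_h|<\eta .
\]
The open set $E=\{\det Dp>1\}$ then has $|E|<\eta$ and $|p(E)|>V-\eta$. Choose finitely many disjoint closed balls $B_i\subset p(E)$, of radii at most $\eta$ and total volume greater than $V-\eta$. Let $I_\ep$ be their inflation. The element $q=p^{-1}I_\ep^{-1}p$ is supported in $E$, so $\nu(q)\leq C\sqrt\eta$ for every $\ep$.

By Lemma~\ref{lem:capacity} there is $p'$ with $\nu(p')<\eta$ whose isotopy coincides with that of $p$ near the preimages of the centers. Put $K=p^{-1}(\bigcup(1-\ep)B_i)$, so that $q(K)=p^{-1}(\bigcup\ep B_i)$. For small $\ep$, the element $I_\ep p'q$ agrees on $K$ with $I_\ep pq=p$, and $|M\setminus p(K)|<\eta$. Lemmas~\ref{lem:inflate} and~\ref{lem:measurable} give
\[
\nu(p)\leq\nu(I_\ep)+\nu(p')+\nu(q)+C\sqrt\eta\leq\pi\sqrt V+C\sqrt\eta .
\]
Letting $\eta\to0$ shows that the distance equals $\pi\sqrt V$.

\smallskip\noindent\textbf{There is no midpoint.}
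Suppose that $\Theta$, with underlying map $\theta$, is at distance $\frac\pi2\sqrt V$ from both $\Phi$ and $\Psi$. Then $Z_\Theta$ must be the spherical midpoint $(Z_\Phi+Z_\Psi)/\sqrt2$. Almost everywhere on the domain of $\Phi$, which has positive measure, this means that
\[
\theta=\ph\qquad\text{and}\qquad\det D\theta=\tfrac12\det D\ph .
\]
By Theorem~\ref{thm:completion}, both maps are pieced together from countably many $C^1$-maps. Two $C^1$-maps have the same derivative almost everywhere on the set where they coincide. This is a contradiction.

Finally we construct such pairs. For $x\in M$ let $\Omega\subset T_xM$ be the open star-shaped domain that $\exp_x$ maps diffeomorphically onto the complement of the cut locus. For small $\lambda$, the maps $\exp_x(\lambda y)\mapsto\exp_x(ty)$, $\lambda\leq t\leq1$, form an isotopy of embeddings of $A=\exp_x(\lambda\Omega)$. Its final image has full measure. Extending it to ambient isotopies along an exhaustion of $A$ by compact sets gives a generalized diffeomorphism with domain $A$. Two different points $x$ and a sufficiently small $\lambda$ give disjoint domains.
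\end{proof}

\begin{question*}[Generalized minimizing geodesics]
The almost minimizing paths in Theorem~\ref{thm:diameter} exchange volume between particles on finer and finer scales, and the completion does not record this exchange. Is there a relaxed problem, finer than the generalized flows of~\cite{GNV}, whose minimum is always attained and equals the $H^1$-distance exactly? By Theorem~\ref{thm:completion}, it would have to keep track of framed braids.
\end{question*}

\begin{question*}[The incompressible case]
Is there a static formula for the Euler--$\alpha$ distance on the volume preserving group? The lower bound of Theorem~\ref{thm:static} remains valid there, but it is far from sharp. Along volume preserving paths one has $\|\log|D\ph|\|_{L^2}\leq C\int_0^1\|v_t\|\,dt$, so the maps $\ph_n$ above show that the intrinsic diameter of this subgroup is infinite.
\end{question*}

\end{document}
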